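# A dimension-free remainder in critical reverse hypercontractivity, and optimal stability of the Blaschke–Santaló inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the sharp reverse hypercontractivity inequality for centered functions by a remainder term of optimal order. Its constant depends on neither the dimension nor the time. For isotropic log-concave inputs we also pass the critical exponent. As consequences we obtain dimension-free quadratic stability of the functional and geometric Blaschke–Santaló inequalities, without symmetry assumptions, and stability in the Banach–Mazur distance with the optimal exponent.

## 1. Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$, let $\gamma_\Sigma=\mathcal N(0,\Sigma)$, and let $P_s$ be the Ornstein–Uhlenbeck semigroup. We identify measures with their densities. A density is *centered* if its barycenter is $0$, and *isotropic* if in addition its covariance is $I$. Put
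$$p_s=1-e^{-2s},\qquad q_s=1-e^{2s}.$$
The letters $c,C$ denote positive absolute constants, and $C_n$ depends only on $n$.

### Known results

Let $F=f\gamma$ be a centered probability density. Nakamura and Tsuji [NT1] proved that
$$\|P_s[f^{1/p_s}]\|_{L^q(\gamma)}\ge 1 \tag{1}$$
for $q=-p_s$, which lies beyond Nelson's time relation. They later reached $q=q_s$ for even $f$ [NT2]. Cordero-Erausquin, Fradelizi and Langharst [CFL] reached $q=q_s$ for all centered $F$; see also [CW]. At $q=q_s$ every $F=\gamma_\Sigma$ gives equality, and these Gaussians show that neither exponent can be improved [NT1].

Define the deficits
$$\delta_s(F)=(e^{2s}-1)\log\|P_s[f^{1/p_s}]\|_{L^{q_s}(\gamma)}\quad(s>0),\qquad \delta_0(F)=\log\frac{(2\pi)^n}{\int F^\circ},$$
where $F^\circ(y)=\inf_x e^{-\langle x,y\rangle}/F(x)$. The best known form of (1) is then $\delta_s(F)\ge0$. For $s=0$ this is the functional Blaschke–Santaló inequality. For a convex body $K$ with barycenter $0$, the classical inequality reads
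$$\delta(K):=\log\frac{|B_2^n|^2}{|K||K^\circ|}\ge0 .$$

I know of no stability estimate for $s>0$. For $s=0$ the following are known.

* Barthe, Böröczky and Fradelizi [BBF] proved stability of the functional inequality, with an exponent and a constant that deteriorate with $n$.
* Böröczky [Bö] bounded the Banach–Mazur distance from $K$ to the ball with exponent $1/(6n)$ in $\delta(K)$. Ball and Böröczky [BB] improved this to $1/(3(n+1))$. Both bounds carry logarithmic factors. Truncated balls show that the exponent cannot exceed $2/(n+1)$. Ivaki [Iv] treated the plane.
* Böröczky, Patsalos and Saroglou [BPS], in their work on Ball's conjectured inequality for symmetric bodies, proved stability in the symmetric difference metric and improved the Banach–Mazur estimate of [BB].

### New results

Write $d(F,G)=\|\sqrt F-\sqrt G\|_{L^2(dx)}$ for the Hellinger distance.

**Theorem 1.** There is an absolute constant $c>0$ such that for all $n\ge1$, all $s\ge0$ and every centered probability density $F=f\gamma$,
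$$\delta_s(F)\ge c\,\inf_{\Sigma>0}d(F,\gamma_\Sigma)^2 .$$
For $s>0$ this says
$$\|P_s[f^{1/p_s}]\|_{L^{q_s}(\gamma)}\ge\exp\Big(\frac{c}{e^{2s}-1}\inf_{\Sigma>0}d(f\gamma,\gamma_\Sigma)^2\Big).$$

For log-concave $F$ the remainder can be taken to be an entropy. Let $D(\cdot\|\cdot)$ be relative entropy, and let $D(F)$ be the relative entropy of $F$ with respect to the Gaussian with the same mean and covariance. Let $\Psi(F)\ge1$ be the Poincaré constant of an isotropic affine image of $F$.

**Theorem 2.** Let $F=f\gamma$ be a centered log-concave probability density, and put $\eta=1/(4+8\Psi(F))$.

(a) $\delta_s(F)\ge\eta\,D(F)$ for all $s\ge0$.

(b) $\delta_s(F)\ge c\min\{D(F),1\}$ for all $s\ge0$.

(c) If $F$ is isotropic and $s>0$, then
$$\|P_s[f^{1/\bar p}]\|_{L^{q_s}(\gamma)}\ge1\qquad\text{for all}\quad 0<\bar p\le\frac{1-e^{-2s}}{1-\eta e^{-2s}} .$$

The recent proof of the KLS conjecture [BKL, Theorem 1.1] gives $\Psi\le C$, so $\eta$ may be replaced by an absolute constant. That preprint is used only in this remark and in Theorem 3(c). Klartag's earlier bound $\Psi\le C\log(n+1)$ [Kl] gives both up to a logarithm.

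For a convex body let $L_K=(\det\operatorname{Cov}K)^{1/2n}|K|^{-1/n}$ be its isotropic constant. Let $d_{BM}\ge1$ denote the affine Banach–Mazur distance. Put $\omega_n(0)=0$ and
$$\omega_2(t)=t^{1/2},\qquad\omega_3(t)=\big(t\log(e+1/t)\big)^{1/2},\qquad\omega_n(t)=t^{2/(n+1)}\quad(n\ge4).$$

**Theorem 3.** Let $K\subset\mathbb R^n$, $n\ge2$, be a convex body with barycenter $0$. Let $E$ be the dilate of $(\operatorname{Cov}K)^{1/2}B_2^n$ with $|E|=|K|$. Then

(a) $\delta(K)\ge c\,\big(|K\triangle E|/|K|\big)^2$;

(b) $d_{BM}(K,B_2^n)\le1+C_n\,\omega_n(\delta(K))$;

(c) $|K||K^\circ|\le(L_{B_2^n}/L_K)^{cn}\,|B_2^n|^2$.

The novelty claimed in (a) is that the constant is absolute and no symmetry is needed. A quadratic bound on the symmetric difference gives by itself only the Banach–Mazur exponent $1/(n+1)$, so (b) needs a further argument.

Section 6 shows that the exponents in Theorems 1, 3(a) and 3(b) are optimal. It also shows that the best constant in Theorem 1 lies in $[c,2]$ for every $n$ and every $s>0$. I do not determine the best constants, or whether the logarithm in $\omega_3$ is needed. Section 7 is a short independent complement, which improves the lower bound of [NT1] for the volume product of well-curved bodies.

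**Method.** We use the time-reversal coupling of Courtade, Fathi and Mikulincer [CFM]; see also Lehec [Le2]. In [CFM], equality is shown to force the unrevealed part of a martingale to be a function of the future noise. Our main step, Proposition 5, is a quantitative form of this fact, uniform in $s$. The use of the Poincaré inequality along the Föllmer process is inspired by [EM, Mk].

## 2. Tools

Write $H(\mu)=D(\mu\|\gamma)$, and let $C_P$ denote the Poincaré constant. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm. We use the standard inequalities $d^2\le D$ and $2d_{TV}^2\le D$ (Pinsker), and Gibbs' inequality
$$\log\int e^\Phi\,d\lambda\ge\int\Phi\,d\pi-D(\pi\|\lambda).$$
We also use the following results.

**(T1) Entropy and drifts** (Föllmer; see [Le1]). If $B$ is a standard Brownian motion and $a$ is an adapted drift, then
$$D\Big(\operatorname{Law}\Big(B_T+\int_0^Ta_t\,dt\Big)\Big\|\,\mathcal N(0,TI)\Big)\le\frac12\,\mathbb E\int_0^T|a_t|^2dt .$$

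**(T2) The Föllmer process** (see [Le1, EM]). Let $\mu=f\gamma$ be a log-concave probability density, and let $b(t,x)=\nabla_x\log\mathbb Ef(x+B_{1-t})$. The equation
$$dX_t=dB_t+b(t,X_t)\,dt,\qquad X_0=0,$$
has a solution on $[0,1]$ adapted to the filtration $(\mathcal F_t)$ of $B$. (Pathwise uniqueness holds because $b$ is smooth for $0<t<1$ and, as $\mu$ has exponential moments, near $(0,0)$.) We have $X_1\sim\mu$, and $(X_t-tX_1)_t$ is a Brownian bridge independent of $X_1$.

Put $u_t=b(t,X_t)$ and $A_t=\nabla b(t,X_t)$. Then
$$\mathbb E\int_0^1|u_t|^2dt=2H(\mu)<\infty,\qquad du_t=A_t\,dB_t .$$
Given $\mathcal F_t$, the density of $X_1$ is proportional to $f(x)e^{-|x-X_t|^2/(2(1-t))}$. Consequently
$$\mathbb E[X_1|\mathcal F_t]=X_t+(1-t)u_t,\qquad S_t:=\operatorname{Cov}(X_1|\mathcal F_t)=(1-t)I+(1-t)^2A_t. \tag{2}$$
This conditional density is $\frac t{1-t}$-strongly log-concave, so the Brascamp–Lieb variance inequality gives
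$$S_t\le\frac{1-t}{t}\,I. \tag{3}$$

**(T3) E. Milman's theorem** ([Mi, Theorem 5.5], with Cheeger's inequality). There is an absolute constant $C_0$ such that every log-concave probability measure $\lambda$ with $d_{TV}(\lambda,\gamma)\le1/\sqrt2$ has $C_P(\lambda)\le C_0$.

**(T4) Fuglede's theorem** ([Fu]; Bonnesen for $n=2$). Let $K$ be a convex body with $|K|=|B_2^n|$, whose surface area is $1+\Delta$ times that of $B_2^n$. If $\Delta$ is small enough in terms of $n$, then $K$ is within Hausdorff distance $C_n\omega_n(\Delta)$ of a unit ball.

## 3. A coupling with an entropy gain

In this section $\mu$ is isotropic and log-concave, and $X,u,A,S$ are as in (T2). Define
$$W(t)=\mathbb E|A_t-\mathbb EA_t|^2,\qquad\mathcal E(\mu)=\frac18\int_0^1t(1-t)W(t)\,dt .$$

**Lemma 4.** With $c_1=1/(4+8C_0)$,
$$\mathcal E(\mu)\ge\frac{H(\mu)}{4+8C_P(\mu)}\qquad\text{and}\qquad\mathcal E(\mu)\ge c_1\min\{H(\mu),1\}.$$

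*Proof.* Put $J_t=\mathbb E\,u_tu_t^{\mathsf T}$ and $j(t)=\operatorname{tr}J_t$. Isotropy and the bridge description give $\mathbb EX_t=0$ and $\mathbb EX_tX_t^{\mathsf T}=\mathbb EX_1X_t^{\mathsf T}=tI$. By (2),
$$\mathbb Eu_t=0,\qquad\mathbb E\,u_tX_t^{\mathsf T}=0 .$$
The law of total covariance then reads
$$I=(1-t)I+(1-t)^2\,\mathbb EA_t+tI+(1-t)^2J_t,$$
so $\mathbb EA_t=-J_t$.

By (2) and Doob's inequality, $u$ is a square-integrable martingale on compact subintervals of $[0,1)$, and $u_0=0$. Itô's isometry shows that $j$ is locally absolutely continuous, with $j(0)=0$ and
$$j'(t)=\mathbb E|A_t|^2=W(t)+|J_t|^2 .$$

Suppose that $T\in(0,1]$ and $M$ satisfy $C_P(\operatorname{Law}X_t)\le Mt$ for $0<t<T$. Apply the Poincaré inequality to each coordinate of $x\mapsto b(t,x)+J_tx$. Evaluated at $X_t$, this map has mean zero and derivative $A_t-\mathbb EA_t$. Hence
$$j(t)+t|J_t|^2=\mathbb E|u_t+J_tX_t|^2\le Mt\,W(t).$$
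It follows that $tj'+2j\le(1+2M)\,tW$ almost everywhere on $(0,T)$. By Tonelli's theorem and $T-t\le T(1-t)$,
$$T\int_0^Tj\,dt=\int_0^T(T-t)(tj'+2j)\,dt\le(1+2M)\,T\int_0^1t(1-t)W\,dt .$$
Thus
$$\mathcal E(\mu)\ge\frac1{4+8M}\cdot\frac12\int_0^Tj\,dt. \tag{4}$$

The Poincaré constant is subadditive under convolution, so
$$C_P(\operatorname{Law}X_t)\le t^2C_P(\mu)+t(1-t)\le t\,C_P(\mu).$$
Taking $T=1$ and $M=C_P(\mu)$ in (4) gives the first claim.

For the second, choose $T\in(0,1]$ with $\frac12\int_0^Tj=\min\{H(\mu),1\}$. For $0<t<T$ the law of $X_t/\sqrt t$ is log-concave, and by (T1) its entropy relative to $\gamma$ is at most $1$. By Pinsker's inequality and (T3), we may take $M=C_0$ in (4). ∎

For $0<\rho<1$, let $\Gamma_\rho$ be the law of $(G,\rho G+\sqrt{1-\rho^2}\,G')$, where $G,G'$ are independent standard Gaussian vectors.

**Proposition 5.** For every log-concave probability density $\nu$ there is a coupling $\pi$ of $\mu$ and $\nu$ with
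$$D(\pi\|\Gamma_\rho)\le\frac{H(\mu)+H(\nu)-\rho^2\,\mathcal E(\mu)}{1-\rho^2}.$$

*Proof.* Put $p=1-\rho^2$ and $\mathcal G_t=\sigma(B_\tau-B_t:t\le\tau\le1)$. All $\sigma$-fields are completed. Note that $\mathcal G_t$ decreases in $t$ and is independent of $\mathcal F_t$.

*Step 1: the coupling.* Let $N$ be a Brownian motion independent of $B$. Then
$$B'_t=\rho(B_1-B_{1-t})+\sqrt p\,N_t$$
is a standard Brownian motion. Let $Y$ be the Föllmer process of $\nu$ driven by $B'$, with drift $v$, and let $\pi$ be the law of $(X_1,Y_1)$. We have
$$Y_1-\rho X_1=\sqrt p\,N_1+\int_0^1a_t\,dt,\qquad a_t:=v_{1-t}-\rho u_t. \tag{5}$$
The vector $v_{1-t}$ is measurable with respect to $\mathcal G_t\vee\sigma(N)$. It is therefore independent of $u_t$, which has mean zero. Hence
$$\mathbb E\int_0^1|a_t|^2dt=2H(\nu)+2\rho^2H(\mu).$$

Set $w_t=\mathbb E[v_{1-t}|B]$. This is obtained by integrating out $N$, so it is $\mathcal G_t$-measurable. Set also
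$$g_t=\mathbb E[a_t|B]=w_t-\rho u_t,\qquad z_t=g_t-\int_0^1g_\tau\,d\tau .$$
Since $\int_0^1z_t\,dt=0$, we may replace $a$ by $a-z$ in (5). Since $z$ is a function of $B$, we have $\mathbb E\int\langle a,z\rangle=\mathbb E\int\langle g,z\rangle=\mathbb E\int|z|^2$. Therefore
$$\mathbb E\int_0^1|a_t-z_t|^2dt=\mathbb E\int_0^1|a_t|^2dt-\mathbb E\int_0^1|z_t|^2dt .$$

Conditionally on $B$, the process $N$ is a Brownian motion and $t\mapsto a_{1-t}-z_{1-t}$ is adapted to it. The chain rule, convexity of relative entropy, and (T1) give
$$\begin{aligned}D(\pi\|\Gamma_\rho)&\le H(\mu)+\mathbb E\,D\big(\operatorname{Law}(Y_1-\rho X_1|B)\,\big\|\,\mathcal N(0,pI)\big)\\&\le H(\mu)+\frac1{2p}\,\mathbb E\int_0^1|a_t-z_t|^2dt\\&=\frac1p\Big(H(\mu)+H(\nu)-\frac12\,\mathbb E\int_0^1|z_t|^2dt\Big).\end{aligned}$$
It remains to prove that $\mathbb E\int_0^1|z_t|^2dt\ge2\rho^2\mathcal E(\mu)$.

*Step 2: separating past and future.* Let $m_t=\frac1{1-t}\int_t^1g_\tau\,d\tau$. Then
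$$\frac d{dt}\big((1-t)|m_t|^2\big)=|m_t-g_t|^2-|g_t|^2,$$
and $(1-t)|m_t|^2\le\int_t^1|g_\tau|^2d\tau\to0$ as $t\to1$. Integrating gives Hardy's identity
$$\int_0^1|m_t-g_t|^2dt=\int_0^1|g_t|^2dt-|m_0|^2=\int_0^1|z_t|^2dt .$$

Put $Z_t=X_1-\mathbb E[X_1|\mathcal F_t]$. By (2),
$$Z_t=B_1-B_t+\int_t^1u_\tau\,d\tau-(1-t)u_t .$$
Therefore
$$m_t-g_t=\Big[\frac1{1-t}\int_t^1w_\tau\,d\tau-w_t+\rho\,\frac{B_1-B_t}{1-t}\Big]-\frac{\rho\,Z_t}{1-t}.$$
The bracket is $\mathcal G_t$-measurable. The best $\mathcal G_t$-measurable approximation of $Z_t$ in $L^2$ is $\bar Z_t=\mathbb E[Z_t|\mathcal G_t]$, so
$$\mathbb E\int_0^1|z_t|^2dt\ge\rho^2\int_0^1\frac{\mathbb E|Z_t-\bar Z_t|^2}{(1-t)^2}\,dt. \tag{6}$$

*Step 3: comparing covariances.* Fix $t\in(0,1)$ and let $\lambda=(1-t)/t$. Because $\bar Z_t$ is independent of $\mathcal F_t$, the matrix $\bar S=\mathbb E[\bar Z_t\bar Z_t^{\mathsf T}|\mathcal F_t]$ is deterministic. By Jensen's inequality and (3), $\bar S\le\mathbb ES_t\le\lambda I$. Moreover
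$$S_t-\bar S=\mathbb E\big[(Z_t-\bar Z_t)Z_t^{\mathsf T}\,\big|\,\mathcal F_t\big]+\mathbb E\big[\bar Z_t(Z_t-\bar Z_t)^{\mathsf T}\,\big|\,\mathcal F_t\big].$$
For random vectors $U,V$, the Cauchy–Schwarz inequality applied row by row gives
$$|\mathbb E\,UV^{\mathsf T}|^2\le\|\mathbb E\,VV^{\mathsf T}\|_{op}\,\mathbb E|U|^2 .$$
Applying this conditionally to both terms yields
$$|S_t-\bar S|^2\le4\lambda\,\mathbb E\big[|Z_t-\bar Z_t|^2\,\big|\,\mathcal F_t\big].$$
By (2), and since $\bar S$ is deterministic,
$$(1-t)^4W(t)=\mathbb E|S_t-\mathbb ES_t|^2\le\mathbb E|S_t-\bar S|^2\le\frac{4(1-t)}t\,\mathbb E|Z_t-\bar Z_t|^2 .$$
Inserting this in (6) gives
$$\mathbb E\int_0^1|z_t|^2dt\ge\frac{\rho^2}4\int_0^1t(1-t)W(t)\,dt=2\rho^2\mathcal E(\mu).\qquad∎$$

## 4. Proofs of Theorems 1 and 2

Fix $s>0$ and write
$$\rho=e^{-s},\qquad p=p_s=1-\rho^2,\qquad r=-q_s .$$
Then $1/p=1+1/r$ and $r\rho^2=p$. We use the convention $0\cdot\infty=0$.

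### 4.1 Duality

For probability densities $F=f\gamma$ and $G=g\gamma$, define
$$F^\bullet(y)=\Big(\int\big(F(x)e^{\rho\langle x,y\rangle}\big)^{1/p}dx\Big)^{-r},\qquad\mathcal B(F,G)=r\log\int f(x)^{1/p}g(y)^{1/p}\,d\Gamma_\rho .$$
The density of $\Gamma_\rho$ is
$$(2\pi)^{-n}p^{-n/2}\exp\Big(-\frac{|x|^2+|y|^2-2\rho\langle x,y\rangle}{2p}\Big).$$
With $k_s=n\log2\pi-\frac{nr}2\log p$, this gives $(P_s[f^{1/p}])^{-r}\gamma=e^{-k_s}F^\bullet$, and
$$\delta_s(F)=k_s-\log\int F^\bullet,\qquad\mathcal B(F,G)=k_s+r\log\iint\big(F(x)G(y)e^{\rho\langle x,y\rangle}\big)^{1/p}dx\,dy. \tag{7}$$
So $\mathcal B$ is symmetric. It is unchanged when $F$ is pushed forward by an invertible matrix $L$ and $G$ by $(L^{\mathsf T})^{-1}$. Integrating first in $x$ in (7) shows that
$$\delta_s(F)=\mathcal B\Big(F,\ F^\bullet\Big/\int F^\bullet\Big)\qquad\text{whenever }0<\int F^\bullet<\infty. \tag{8}$$

**Lemma 6.** Let $F$ be a centered probability density, and let $h\ge0$ be measurable with $\{h>0\}=\{F>0\}$. Then $y\mapsto(\int h(x)e^{\langle x,y\rangle}dx)^{-r}$ is log-concave and integrable. In particular, so is $F^\bullet$.

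*Proof.* The function $\Lambda(y)=\log\int h(x)e^{\langle x,y\rangle}dx\in(-\infty,\infty]$ is convex by Hölder's inequality and lower semicontinuous by Fatou's lemma. Every open half-space with $0$ on its boundary has positive $F$-mass, so $\Lambda\to\infty$ along every ray. The sublevel sets of $\Lambda$ are closed, convex and contain no ray, hence are compact. It follows that $\Lambda(y)\ge\alpha|y|-\alpha'$ for some $\alpha,\alpha'>0$. ∎

**Proposition 7.** If $F,G$ are log-concave probability densities and at least one of them is centered, then
$$\mathcal B(F,G)\ge\max\Big\{\frac{D(F)}{4+8\Psi(F)},\ c_1\min\{D(F),1\}\Big\}.$$

*Proof.* By linear invariance, assume that $\operatorname{Cov}F=I$. Let $m$ be the mean of $F$. Then $\mu=F(\cdot+m)=f_0\gamma$ is isotropic and $H(\mu)=D(F)$. Translating $x$ in (7) gives
$$\mathcal B(F,G)=r\log\int\big(f_0(x)\,g(y)\,e^{\rho\langle m,y\rangle}\big)^{1/p}d\Gamma_\rho .$$
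Apply Gibbs' inequality with the coupling $\pi$ of $\mu$ and $G$ from Proposition 5. The term $\langle m,y\rangle$ has mean zero under $\pi$, because either $m=0$ or $G$ is centered. Hence
$$\mathcal B(F,G)\ge r\Big(\frac{H(\mu)+H(G)}p-D(\pi\|\Gamma_\rho)\Big)\ge\frac{r\rho^2}p\,\mathcal E(\mu)=\mathcal E(\mu).$$
Now apply Lemma 4. ∎

### 4.2 Proof of Theorem 2 for $s>0$

If $\int F^\bullet=0$, then $\delta_s(F)=\infty$. Otherwise (a) and (b) follow from Lemma 6, (8) and Proposition 7.

For (c), let $\phi=P_s[f^{1/\bar p}]$. The function $\phi^{-r}\gamma$ is a constant multiple of
$$y\mapsto\Big(\int f(x)^{1/\bar p}\,e^{-|x|^2/(2p)}\,e^{\rho\langle x,y\rangle/p}\,dx\Big)^{-r}.$$
By Lemma 6 it is log-concave and integrable. If its integral vanishes, then $\|\phi\|_{L^{-r}(\gamma)}=\infty$. Otherwise normalize it to a probability density $\nu=g\gamma$. Then
$$\|\phi\|_{L^{-r}(\gamma)}=\int\phi\,g^{1/p}d\gamma=\int f(x)^{1/\bar p}g(y)^{1/p}\,d\Gamma_\rho .$$
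Gibbs' inequality, Proposition 5 and Lemma 4 give
$$\log\|\phi\|_{L^{-r}(\gamma)}\ge\frac{H(F)}{\bar p}+\frac{H(\nu)}p-\frac{(1-\eta\rho^2)H(F)+H(\nu)}p .$$
The right side is nonnegative when $\bar p\le p/(1-\eta\rho^2)$. ∎

### 4.3 Proof of Theorem 1 for $s>0$

We may assume that $\delta:=\delta_s(F)<\infty$. By Lemma 6, $G=F^\bullet/\int F^\bullet$ is a log-concave probability density. Let $\beta$ be its barycenter and let $G_0=G(\cdot+\beta)$. By (8), integrating first in $y$ in (7),
$$\delta=k_s+r\log\int F(x)^{1+1/r}\,G_0^\bullet(x)^{-1/r}\,e^{\rho\langle x,\beta\rangle/p}\,dx .$$
Since $\delta<\infty$, we have $G_0^\bullet>0$ almost everywhere on $\{F>0\}$. By Lemma 6, $\tilde F=G_0^\bullet/\int G_0^\bullet$ is therefore a log-concave probability density. Jensen's inequality and the centering of $F$ give
$$\delta=\delta_s(G_0)+r\log\int F\,(F/\tilde F)^{1/r}e^{\rho\langle x,\beta\rangle/p}\,dx\ge\delta_s(G_0)+D(F\|\tilde F).$$
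By (8) and symmetry, $\delta_s(G_0)=\mathcal B(\tilde F,G_0)$. As $G_0$ is centered, Proposition 7 yields
$$\delta\ge D(F\|\tilde F)+c_1\min\{D(\tilde F),1\}\ge0. \tag{9}$$

It remains to control the mean of $\tilde F$. Real log-concave variables $\xi$ with mean $0$ and variance $1$ have uniformly exponential tails. So there is an absolute $t_0>0$ such that $\log\mathbb Ee^{t\xi}\le Ct^2$ for $0\le t\le t_0$. Since $d^2\le2$, we may assume that $\delta<\min\{c_1,t_0^2\}$. Then (9) gives
$$D(F\|\tilde F)\le\delta,\qquad D(\tilde F)\le\delta/c_1 .$$

Let $m$ and $\Sigma$ be the mean and covariance of $\tilde F$, and let $\ell=|\Sigma^{-1/2}m|$. If $\ell>0$, put $\xi(x)=\langle\Sigma^{-1}m,m-x\rangle/\ell$. Under $\tilde F$ this variable is log-concave with mean $0$ and variance $1$. Under $F$ it has mean $\ell$. Gibbs' inequality gives
$$t\ell\le\delta+Ct^2\qquad(0<t\le t_0).$$
Taking $t=\sqrt\delta$, or letting $t\to0$ if $\delta=0$, we get $\ell\le C\sqrt\delta$.

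Finally, $D(\mathcal N(m,\Sigma)\|\gamma_\Sigma)=\ell^2/2$. The triangle inequality and $d^2\le D$ give
$$d(F,\gamma_\Sigma)\le\sqrt{D(F\|\tilde F)}+\sqrt{D(\tilde F)}+\ell/\sqrt2\le C\sqrt\delta.\qquad∎$$

### 4.4 The case $s=0$

Since $\rho/p=1/(r\rho)$,
$$F^\bullet(y)=\Big(\int F(x)\big(F(x)e^{\langle x,y\rangle/\rho}\big)^{1/r}dx\Big)^{-r}\ge F^\circ(y/\rho).$$
Thus $\delta_s(F)\le k_s-n\log\rho-\log\int F^\circ$. As $s\to0$ we have $k_s\to n\log2\pi$ and $\rho\to1$. Hence
$$\delta_0(F)\ge\limsup_{s\to0}\delta_s(F).$$
The lower bounds in Theorems 1, 2(a) and 2(b) do not depend on $s$, so they hold for $s=0$. ∎

## 5. Proof of Theorem 3

Let
$$F_K(x)=\frac{|B_2^n|}{(2\pi)^{n/2}|K|}\,e^{-\|x\|_K^2/2}.$$
This is the law of $\chi U$, where $U$ is uniform on $K$ and $\chi$ is an independent chi variable with $n+2$ degrees of freedom. So $F_K$ is centered and log-concave, with covariance $(n+2)\operatorname{Cov}K$. Also $\int\|x\|_K^2F_K=n$, and the Legendre transform of $\frac12\|\cdot\|_K^2$ is $\frac12\|\cdot\|_{K^\circ}^2$. These facts give
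$$\delta_0(F_K)=\delta(K),\qquad D(F_K)=n\log(L_K/L_{B_2^n}).$$
Part (c) now follows from Theorem 2(a) and the bound $\Psi\le C$ of [BKL].

For (a) and (b), apply a linear map so that $E=B_2^n$, and write $\delta=\delta(K)$. Let $R_K$ and $h_K$ be the radial and support functions of $K$. Let $\sigma$ be the uniform probability measure on the sphere, and put $\varphi=R_K^n$, so that $\int\varphi\,d\sigma=1$.

The map $x\mapsto x/|x|$ sends $F_K$ to $\varphi\,\sigma$. It sends the Gaussian with the same mean and covariance, which is now rotation invariant, to $\sigma$. Relative entropy decreases under push-forward, so Theorem 2(b) gives
$$\delta\ge c\min\Big\{\int\varphi\log\varphi\,d\sigma,\ 1\Big\}. \tag{10}$$
Since $\int|\varphi-1|\,d\sigma=|K\triangle B_2^n|/|K|\le2$, Pinsker's inequality proves (a).

For (b), John's theorem gives $d_{BM}(K,B_2^n)\le n$, so we may assume that $\delta$ is small in terms of $n$. Then (a) and convexity force
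$$\tfrac12B_2^n\subset K\subset2B_2^n .$$
Indeed, if the first inclusion fails, then $K$ misses a cap of $B_2^n$ of height $1/2$. If only the second fails, then $K$ contains the convex hull of $\frac12B_2^n$ and a point of norm $2$. In either case $|K\triangle B_2^n|$ is bounded below in terms of $n$.

So $2^{-n}\le\varphi\le2^n$, and on this range $(\varphi-1)^2/\varphi\le C_n(\varphi\log\varphi-\varphi+1)$. By (10),
$$\int R_K^{-n}\,d\sigma=1+\int\frac{(\varphi-1)^2}{\varphi}\,d\sigma\le1+C_n\delta .$$
On the other hand,
$$\int h_K^{-n}\,d\sigma=\frac{|K^\circ|}{|B_2^n|}=e^{-\delta}\ge1-\delta .$$
Since $\frac12\le R_K\le h_K\le2$, we have $R_K^{-n}-h_K^{-n}\ge n2^{-n-1}(h_K-R_K)$. Also $\int R_K\,d\sigma\le1$ by Jensen's inequality. Subtracting the last two displays therefore gives
$$\int h_K\,d\sigma\le1+C_n\delta .$$
By the Alexandrov–Fenchel inequalities, the surface area of $K$ is at most $(\int h_K\,d\sigma)^{n-1}$ times that of $B_2^n$. So (T4) applies with $\Delta\le C_n\delta$, which proves (b). ∎

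## 6. Optimality

**Theorems 1 and 2(a,b).** Fix $n$ and $s>0$. Take $h\in C_c^\infty(\mathbb R^n)$ of norm $1$ in $L^2(\gamma)$ and orthogonal to all polynomials of degree at most $2$. For small $\varepsilon$, the density $F=(1+\varepsilon h)\gamma$ is isotropic and log-concave. Taylor expansion gives
$$\delta_s(F)=\frac{\varepsilon^2}2\cdot\frac{1-\rho^{-4}\|P_sh\|_{L^2(\gamma)}^2}{1-\rho^2}+o(\varepsilon^2),$$
$$D(F)=\frac{\varepsilon^2}2+o(\varepsilon^2),\qquad\inf_\Sigma d(F,\gamma_\Sigma)^2=\frac{\varepsilon^2}4+o(\varepsilon^2).$$
The last formula holds because the functions $\sqrt{\gamma_\Sigma/\gamma}$ form a smooth manifold in $L^2(\gamma)$ whose tangent space at $1$ consists of quadratic polynomials.

We can choose $h$ arbitrarily close to a normalized cubic Hermite polynomial. Then $\|P_sh\|_{L^2(\gamma)}^2$ is arbitrarily close to $\rho^6$. So for each $n$ and $s>0$, the constant in Theorem 1 is at most $2$, and the constants in Theorem 2(a,b) are at most $1$. No smaller power of $d$ or $D$ is possible.

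**Theorem 3(a,b).** Let $R_K=1+\varepsilon Y$, where $Y$ is a nonzero spherical harmonic of degree $4$. For small $\varepsilon$ the body $K$ is symmetric and convex, and $h_K=R_K+O(\varepsilon^2)$. Hence $\delta(K)=O(\varepsilon^2)$. To first order, ellipsoids near the ball involve only harmonics of degree at most $2$. So both $|K\triangle E|$ and $d_{BM}(K,B_2^n)-1$ are of order $\varepsilon$. This shows that the exponent is optimal in (a), and in (b) for $n=2,3$.

For $n\ge4$, take the truncated ball $K=B_2^n\cap\{|x_n|\le1-\varepsilon\}$, as in [Bö]. Since $K^\circ\supset B_2^n$, we have $\delta(K)\le C_n\varepsilon^{(n+1)/2}$. Suppose that a quadratic form $Q$ satisfies $\|\cdot\|_K^2\le Q\le\lambda^2\|\cdot\|_K^2$. For small $\varepsilon$, the parallelogram law gives
$$1+(1-\varepsilon)^{-2}\le Q(e_1)+Q(e_n)=Q\Big(\frac{e_1+e_n}{\sqrt2}\Big)+Q\Big(\frac{e_1-e_n}{\sqrt2}\Big)\le2\lambda^2 .$$
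Hence $d_{BM}(K,B_2^n)^2\ge1+\varepsilon$, and the exponent $2/(n+1)$ is optimal.

## 7. Complement: the lower bound for well-curved bodies

Let $0<\kappa\le1$. Suppose that $\psi:\mathbb R^n\to\mathbb R$ and its Legendre transform $\psi^*$ are both $\kappa$-strongly convex. In [NT1] it is proved that
$$\int e^{-\psi}\int e^{-\psi^*}\ge(2\pi)^n\big(\kappa^2e^{1-\kappa^2}\big)^{n/2}.$$
Integrating over the graph of $\nabla\psi$, in the spirit of Kuperberg [Ku] and Berndtsson [Be], gives a better constant.

**Proposition 8.** Under the same hypothesis,
$$\int e^{-\psi}\int e^{-\psi^*}\ge(2\pi)^n\Big(\frac{4\kappa}{(1+\kappa)^2}\Big)^n .$$
In particular, if $\psi=\frac12\|\cdot\|_K^2$ satisfies the hypothesis after a linear map, then $|K||K^\circ|\ge\big(4\kappa/(1+\kappa)^2\big)^n|B_2^n|^2$.

*Proof.* The maps $\nabla\psi$ and $z(x)=\frac12(x+\nabla\psi(x))$ are bi-Lipschitz bijections of $\mathbb R^n$, and $\kappa I\le\nabla^2\psi\le\kappa^{-1}I$ almost everywhere. Substitute $y=\nabla\psi(x)$ in $\int e^{-\psi^*(y)}dy$ and use $\psi(x)+\psi^*(\nabla\psi(x))=\langle x,\nabla\psi(x)\rangle$. The Cauchy–Schwarz inequality gives
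$$\Big(\int e^{-\psi}\int e^{-\psi^*}\Big)^{1/2}\ge\int e^{-\langle x,\nabla\psi(x)\rangle/2}\sqrt{\det\nabla^2\psi}\,dx .$$
Now $\langle x,\nabla\psi(x)\rangle\le|z(x)|^2$, and $\sqrt\lambda\ge\frac{2\sqrt\kappa}{1+\kappa}\cdot\frac{1+\lambda}2$ for $\lambda\in[\kappa,\kappa^{-1}]$. So the right side is at least
$$\Big(\frac{2\sqrt\kappa}{1+\kappa}\Big)^n\int e^{-|z(x)|^2/2}\det\nabla z\,dx=\Big(\frac{2\sqrt\kappa}{1+\kappa}\Big)^n(2\pi)^{n/2}.\qquad∎$$

This improves on [NT1] for every $\kappa<1$, because $2\log\frac2{1+\kappa}\ge1-\kappa>\frac{1-\kappa^2}2$. For large $n$ it also exceeds the Mahler bounds, whose proofs were recently announced in [OA]: the simplex bound when $\kappa\ge1/7$, and the cube bound when $\kappa\ge1/4$. For small $\kappa$ the Mahler bounds are better.

## References

[BB] K. Ball, K. J. Böröczky, *Stability of some versions of the Prékopa–Leindler inequality*, arXiv:0909.3742.

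[BBF] F. Barthe, K. J. Böröczky, M. Fradelizi, *Stability of the functional forms of the Blaschke–Santaló inequality*, arXiv:1206.0369.

[Be] B. Berndtsson, *Complex integrals and Kuperberg's proof of the Bourgain–Milman theorem*, Adv. Math. 388 (2021).

[BKL] P. Bizeul, B. Klartag, J. Lehec, *Presenting a proof of the Kannan–Lovász–Simonovits conjecture*, arXiv:2610.05474.

[Bö] K. J. Böröczky, *Stability of the Blaschke–Santaló and the affine isoperimetric inequality*, arXiv:0901.3340.

[BPS] K. J. Böröczky, K. Patsalos, C. Saroglou, *On Ball's conjectured Santaló type inequality*, arXiv:2602.20325.

[CFL] D. Cordero-Erausquin, M. Fradelizi, D. Langharst, *On a Santaló point for Nakamura–Tsuji's Laplace transform inequality*, arXiv:2409.05541.

[CFM] T. Courtade, M. Fathi, D. Mikulincer, *Stochastic proof of the sharp symmetrized Talagrand inequality*, arXiv:2407.09465.

[CW] T. Courtade, E. Wang, *Generalized Blaschke–Santaló-type inequalities, without symmetry restrictions*, arXiv:2509.08998.

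[EM] R. Eldan, D. Mikulincer, *Stability of the Shannon–Stam inequality via the Föllmer process*, Probab. Theory Related Fields 177 (2020).

[Fu] B. Fuglede, *Stability in the isoperimetric problem for convex or nearly spherical domains in $\mathbb R^n$*, Trans. Amer. Math. Soc. 314 (1989).

[Iv] M. N. Ivaki, *Stability of the Blaschke–Santaló inequality in the plane*, arXiv:1405.5384.

[Kl] B. Klartag, *Logarithmic bounds for isoperimetry and slices of convex sets*, Ars Inveniendi Analytica (2023).

[Ku] G. Kuperberg, *From the Mahler conjecture to Gauss linking integrals*, Geom. Funct. Anal. 18 (2008).

[Le1] J. Lehec, *Representation formula for the entropy and functional inequalities*, Ann. Inst. H. Poincaré Probab. Statist. 49 (2013).

[Le2] J. Lehec, *On the stochastic proof of the Blaschke–Santaló inequality*, arXiv:2512.08454.

[Mi] E. Milman, *On the role of convexity in isoperimetry, spectral gap and concentration*, Invent. Math. 177 (2009).

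[Mk] D. Mikulincer, *Stability of Talagrand's Gaussian transport-entropy inequality via the Föllmer process*, Israel J. Math. 242 (2021).

[NT1] S. Nakamura, H. Tsuji, *Hypercontractivity beyond Nelson's time and its applications to Blaschke–Santaló inequality and inverse Santaló inequality*, arXiv:2212.02866.

[NT2] S. Nakamura, H. Tsuji, *The functional volume product under heat flow*, arXiv:2401.00427.

[OA] OpenAI, *The Mahler conjecture for general convex bodies* and *The symmetric Mahler conjecture and its equality cases*, preprints (2026), github.com/openai/math.
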